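# Beyond Mahler's inequality: the equivariant problem in dimension three, and the volume of Funk balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle two problems that refine Mahler's conjecture. First, we complete the solution of the problem of Iriyeh and Shibata in dimension three: for every finite group $G\subset O(3)$, the minimal volume product of $G$-invariant convex bodies and all minimizers are now determined. In the four infinite families that remained open, the minimizers are pyramids, antiprisms and their polars. One tool is a symmetrization, valid in every dimension, that *decreases* the volume product. Second, we prove in every dimension the conjecture of Faifman, Vernicos and Walsh that Hanner polytopes minimize the volume of Funk balls of each radius among centrally symmetric bodies. We also show that there are no other minimizers.

## 1. Known results and new results

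For a convex body $K\subset\mathbb R^n$, let $|K|$ be its volume, $K^\circ$ its polar, and $\mathcal P(K)=\min_z|K|\,|(K-z)^\circ|$ its volume product. Mahler conjectured that simplices minimize $\mathcal P$, and that $\mathcal P(K)\ge4^n/n!$ when $K=-K$.

In dimension three, the symmetric conjecture was proved by Iriyeh and Shibata [IS1]. The general one, with equality only for tetrahedra, was proved by Chen, Li, Xi and Xu [CLXX]. OpenAI has recently announced proofs of both in all dimensions, with their equality cases [O1, O2]. These results leave open the two problems below.

### 1.1. Bodies with symmetry

Iriyeh and Shibata [IS2] asked for the minimum and the minimizers of $\mathcal P$ among bodies invariant under a given finite group $G\subset O(n)$. Mahler's conjectures are the cases $G=\{I\}$ and $G=\{\pm I\}$.

A planar body with a rotational symmetry of order $\ell\ge3$ has
$$\mathcal P\ge \pi_\ell:=\ell^2\sin^2(\pi/\ell),$$
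with equality only for a regular $\ell$-gon $P_\ell$ [BMMR].

In dimension three, the groups left open are listed in [IS3, Remark 1.5]. After [CLXX], what remains is four infinite families: $C_\ell\subset C_{\ell v}$ and $S_{2\ell}\subset D_{\ell d}$ for $\ell\ge4$, in Schoenflies notation. We settle all four.

**Theorem 1.** *Let $\ell\ge3$, $\alpha=\pi/\ell$, $c=\cos\alpha$, and let $K\subset\mathbb C\times\mathbb R$ be a convex body.*

*(a) If $K$ is invariant under $(x,z)\mapsto(e^{2i\alpha}x,z)$, which generates $C_\ell$, then*
$$\mathcal P(K)\ge\tfrac{256}{243}\,\pi_\ell .$$
*Equality holds exactly for right pyramids over a regular $\ell$-gon.*

*(b) If $K$ is invariant under $g(x,z)=(e^{i\alpha}x,-z)$, which generates $S_{2\ell}$, then*
$$\mathcal P(K)\ge\frac{16\ell^2}{9}\cdot\frac{(1-c)(1+2c)}{1+c}.$$
*Equality holds exactly when $K$ or $K^\circ$ is an antiprism, that is, the convex hull of one $g$-orbit.*

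Suitably rotated, these minimizers are invariant under $C_{\ell v}$ and $D_{\ell d}$ respectively. The classification is therefore complete:

| $G$ | minimizers (the $G$-invariant ones) | source |
|---|---|---|
| subgroups of $T_d$ | tetrahedra | [BF, IS2, IS3, CLXX] |
| $S_2,C_{2h},D_{2h},S_6,D_{3d},T_h,O,O_h$ | parallelepipeds, their polars | [BF, IS1, IS2] |
| $C_{\ell h},D_\ell,D_{\ell h}$, $\ell\ge3$ | $\ell$-gonal prisms, their polars | [BF, IS2] |
| $I,I_h$ | icosahedra, dodecahedra | [BF, IS2] |
| $C_\ell,C_{\ell v}$, $\ell\ge4$ | $\ell$-gonal pyramids | **Theorem 1(a)** |
| $S_{2\ell},D_{\ell d}$, $\ell\ge4$ | $\ell$-gonal antiprisms, their polars | **Theorem 1(b)** |

Part (a) comes from a result in all dimensions $n\geq3$. For $K\subset\mathbb C\times\mathbb R^{n-2}$, write $K_z=\{x:(x,z)\in K\}$. Given a planar convex body $C$ with $0\in\operatorname{int}C$, form $K[C]$ by replacing each nonempty $K_z$ with the dilate of $C$ of the same area. Then $|K[C]|=|K|$, and $K[C]$ is convex by the Brunn–Minkowski inequality.

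**Theorem 2.** *Suppose that $0\in\operatorname{int}K$ and that $K$ is invariant under the rotation of the factor $\mathbb C$ by $2\pi/\ell$, $\ell\ge3$. Then, with $P_\ell$ centred at $0$,*
$$|K^\circ|\ge|K[P_\ell]^\circ|.$$

Let $G=C_{\ell_1}\times\dots\times C_{\ell_k}$, with all $\ell_i\geq3$, act by rotating $k$ orthogonal planes of $\mathbb R^n$. A *$G$-join* is the convex hull of regular $\ell_i$-gons parallel to these planes and of $n+1-3k$ further points, where the points and the centres of the polygons form an affine basis of the fixed space of $G$.

**Corollary 3.** *Let $m_n$ be the minimum of $\mathcal P$ in $\mathbb R^n$. Every $G$-invariant body satisfies*
$$\mathcal P(K)\ge m_n\prod_{i=1}^k\frac{\pi_{\ell_i}}{\pi_3}.$$
*If $n\ge3k-1$ and simplices are the only minimizers of $\mathcal P$ in $\mathbb R^n$, then equality holds exactly for $G$-joins.*

The hypothesis on simplices is the theorem of [CLXX] for $n=3$, and is announced in [O2] for all $n$. Theorem 1(a) is the case $n=3$, $k=1$, where $m_3=64/9$ and $\pi_3=27/4$. Bodies of revolution were treated earlier by Meyer and Reisner [MR].

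### 1.2. Funk balls

In the Funk geometry of $K$, the forward ball of radius $R$ about $0$ is $\tau K$, where $\tau=1-e^{-R}$. Its Holmes–Thompson volume is $\int_{\tau K}|(K-x)^\circ|\,dx$, divided by the volume of the Euclidean unit ball.

Faifman, Vernicos and Walsh [FVW, Conjecture 1.1] conjectured that among symmetric bodies this volume is minimized, for every $R$, by the Hanner polytopes. These are the bodies built from segments by products and polarity. They proved the conjecture for unconditional bodies.

The limit $R\to0$ is the symmetric Mahler inequality. The limit $R\to\infty$ is Kalai's flag conjecture, which was recently deduced from Mahler's inequality in [F]. To our knowledge the conjecture was open for every finite $R>0$.

**Theorem 4.** *For every convex body $K=-K\subset\mathbb R^n$ and every $0<\tau<1$,*
$$\int_{\tau K}|(K-x)^\circ|\,dx\ \ge\ \frac{2^n}{n!}\Big(\log\frac{1+\tau}{1-\tau}\Big)^n .$$
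*Equality holds exactly for linear images of Hanner polytopes.*

We do not treat the non-symmetric conjecture of [FVW].

### 1.3. Origin of the methods

Theorem 2 rests on averaging the supporting hyperplanes of $K$ over one period of a well-chosen section. Theorem 1(b) starts from the signed volume and equipartition method of [IS1–IS3], which goes back to Meyer [Me]. The basic estimate of that method is not sufficient here, and the main work is to recover the deficit from convexity.

The proof of Theorem 4 follows the scheme of [O1]: a conformal "lens" (compare Gross [G]), a holomorphic mass bound, and metric medians for the equality case. The new ingredient is a convex lens whose two sides carry different harmonic measures, matched to the Funk density. We give the whole argument and assume no result of [O1].

Sections 2, 3 and 4 are independent of one another. We use freely that invariant bodies can be approximated by smooth invariant bodies of positive curvature [IS3, Proposition 2.3].

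## 2. Polygonal symmetrization

Let $E$ be the projection of $K$ to $\mathbb R^{n-2}$. Put $A(z)=|K_z|$ and
$$\rho(w)=\inf_{z\in\operatorname{int}E}\frac{1-\langle z,w\rangle}{\sqrt{A(z)}}\qquad(w\in E^\circ).$$
By the definition of polarity, the section of $K[C]^\circ$ over $w$ is $\rho(w)\sqrt{|C|}\,C^\circ$. Hence
$$|K[C]^\circ|=|C|\,|C^\circ|\int_{E^\circ}\rho(w)^2\,dw. \tag{1}$$

**Proof of Theorem 2.** By continuity we may take $K$ smooth and strictly convex. Put $\alpha=\pi/\ell$ and fix $w\in\operatorname{int}E^\circ$. Since $A=0$ on $\partial E$, the infimum $\rho(w)$ is attained at an interior point $z$. There
$$\nabla A(z)=-\frac{2A(z)\,w}{1-\langle z,w\rangle}.$$

Parametrize $\partial K_z$ by arc length as $\gamma(s)$, with outer unit normal $\mathbf n(s)$. The supporting half-space of $K$ at $(\gamma(s),z)$ has the form
$$\langle\mathbf n(s),x'\rangle\le\langle\mathbf n(s),\gamma(s)\rangle+\langle\beta(s),z'-z\rangle .$$
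Here $\beta$ is the normal velocity of $\partial K_z$ as $z$ varies, so $\oint\beta\,ds=\nabla A(z)$. Also $\oint\langle\mathbf n,\gamma\rangle\,ds=2A(z)$.

Integrate the inequality over the arc from a point $x\in\partial K_z$ to $e^{2i\alpha}x$. By symmetry this arc carries $1/\ell$ of each of these two integrals. On it,
$$\int\mathbf n\,ds=-i(e^{2i\alpha}-1)x=2\sin\alpha\,e^{i\alpha}x.$$
So for every $(x',z')\in K$,
$$2\ell\sin\alpha\,\langle e^{i\alpha}x,x'\rangle\le2A(z)+\langle\nabla A(z),z'-z\rangle=2A(z)\,\frac{1-\langle z',w\rangle}{1-\langle z,w\rangle}.$$
Since $x\in\partial K_z$ was arbitrary, this says that
$$(K^\circ)_w\supset\frac{\ell\sin\alpha\,(1-\langle z,w\rangle)}{A(z)}\,e^{i\alpha}K_z .$$
The right side has area $\pi_\ell\,\rho(w)^2$. Integrate in $w$ and use (1). ∎

**Proof of Corollary 3.** The point at which the minimum defining $\mathcal P$ is attained is unique, so it is fixed by every symmetry. By (1), the ratio $\mathcal P(K[C])/\mathcal P(C)$ is therefore the same for all $C$ with a rotational symmetry about $0$. Applied in the first plane, Theorem 2 gives
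$$\mathcal P(K)\ge\mathcal P(K[P_{\ell_1}])=\frac{\pi_{\ell_1}}{\pi_3}\,\mathcal P(K[P_3]).$$
The body $K[P_3]$ is invariant under $C_3\times C_{\ell_2}\times\dots\times C_{\ell_k}$. Repeating the step in the other planes proves the inequality. For a $G$-join, every step is an equality and the final body is a simplex.

For the converse, induct on the number of $i$ with $\ell_i\ne3$. If there is none, $K$ is a simplex. Each generator has a fixed space of codimension two, so it acts on the vertices as a single $3$-cycle. These cycles commute and generate different groups, so they are disjoint. Thus $K$ is a $G$-join.

Now let $\ell_1\neq3$. The body $K[P_3]$ is extremal for its group, so it is a join of the required kind. In particular, it is the join of a triangle over some point $z_0$ with a set $J\subset\{x=0\}$. The join of $K_{z_0}\times\{z_0\}$ with $J$ lies in $K$ and has the same volume, so it equals $K$. Then $K=K[K_{z_0}]$, and equality forces $\mathcal P(K_{z_0})=\pi_{\ell_1}$. By [BMMR], $K_{z_0}$ is a regular $\ell_1$-gon. ∎

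## 3. The antiprism: proof of Theorem 1(b)

### 3.1. Planar facts

For an oriented plane curve $\gamma$, put $[\gamma]=\int_\gamma\det(q,dq)$. Let $\gamma$ be a counterclockwise boundary arc of a convex body $D$, from $p$ to $p'$. Comparing the triangle $pqp'$ with the cap bounded by $\gamma$ gives
$$\det(p,q)+\det(q,p')\le[\gamma]\qquad(q\in D). \tag{2}$$

Let $x,y\in\partial K$ be linearly independent. Normalize area in their plane so that the triangle $0xy$ has area $1$. Let $\mu(x,y)\ge1$ be the area of $K\cap\operatorname{pos}(x,y)$, where $\operatorname{pos}$ denotes the positive hull. The polar of the section of $K$ by this plane is
$$D(x,y)=\{(\langle q,x\rangle,\langle q,y\rangle):q\in K^\circ\}.$$

Choose *normals* $x^\circ,y^\circ\in K^\circ$, meaning that $\langle x^\circ,x\rangle=\langle y^\circ,y\rangle=1$. Their images in $D(x,y)$ are $(1,1-A)$ and $(1-B,1)$, with $A,B\ge0$. Let $\gamma$ be the counterclockwise boundary arc from the first image to the second, and set $M(x,y)=\mu(x,y)[\gamma]$. Applying (2) to the section, and then to its polar, gives
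$$\frac{(1,1)}{\mu}\in D,\qquad M\ge\mu\,(Aq_1+Bq_2)\ \text{ for all }q\in D,\qquad M\ge A+B. \tag{3}$$

We also use the known equality case [IS3, Lemma 2.7]. If $M=A+B$ and $\mu>1$, then the arc of $\partial K$ from $x$ to $y$ consists of two segments, lying on the lines $\langle x^\circ,\cdot\rangle=1$ and $\langle y^\circ,\cdot\rangle=1$.

### 3.2. An equipartition and the basic estimate

Put
$$t=\frac{1-c}{1+c},\qquad\text{so that}\qquad(1+c)(1+t)=2,\quad c(1+t)=1-t.$$
Scale vertically so that $N=(0,1)\in\partial K$. Averaging over the rotations $g^{2j}$ shows that $K\subset\{|z|\le1\}$.

In the vertical half-plane of azimuth $\phi$, let $v(\phi)\in\partial K$ be the point whose ray bisects the area of the section of $K$ by that half-plane. Then $v(\phi+\alpha)=gv(\phi)$. The function
$$W(\phi)=|K\cap\operatorname{pos}(N,v(\phi),v(\phi+\alpha))|$$
is continuous and $2\alpha$-periodic. Hence $W(\phi)=W(\phi+\alpha)$ for some $\phi$.

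Replace $\phi$ by $\phi+\alpha$ if necessary, then rotate and scale horizontally. We may thus assume that $v:=v(\phi)=(1,h)$ with $0\le h\le1$. Put $v_j=g^jv$. The $4\ell$ cones $\operatorname{pos}(\pm N,v_j,v_{j+1})$ tile space, and each contains the volume $W=|K|/(4\ell)$ of $K$. Set
$$\mu=\mu(v,N)=\mu(v,-N),\qquad\nu=\mu(v_0,v_1),\qquad h'=h\nu/\mu .$$
The symmetric operator $Q=\frac12(g+g^{-1})$ is $(x,z)\mapsto(cx,-z)$. It maps $K$ and $K^\circ$ into themselves, and
$$\tfrac12(v_1+v_{-1})=Qv=cv-(1+c)hN. \tag{4}$$

For each cone $\sigma$ of the tiling, let
$$p_\sigma=\frac1{3W}\int_{\partial K\cap\sigma}\mathbf n\,dS,$$
where $\mathbf n$ is the outer unit normal. Since $3W=\int_{\partial K\cap\sigma}h_K(\mathbf n)\,dS$, with $h_K$ the support function, $p_\sigma$ is an average of the points $\mathbf n/h_K(\mathbf n)$. So $p_\sigma\in K^\circ$.

If $x_1,x_2,x_3$ are the positively oriented generators of $\sigma$, their determinant is $\sin\alpha$. The divergence theorem gives $6Wp_\sigma=\sum_{\rm cyclic}\mu(x_1,x_2)\,x_1\times x_2$. Hence the functionals $p_\sigma$ fit together into a continuous piecewise linear function $\psi\le h_{K^\circ}$, with
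$$\psi(v_j)=\omega\mu,\qquad\psi(\pm N)=\omega\nu,\qquad\omega=\frac{\sin\alpha}{6W}.$$
Writing $S_{K^\circ}$ for the surface area measure, we obtain
$$3|K^\circ|=\int h_{K^\circ}\,dS_{K^\circ}\ge\int\psi\,dS_{K^\circ}. \tag{5}$$

To evaluate the last integral, keep $\psi$ fixed and approximate $K^\circ$ by smooth, positively curved, $g$-invariant bodies $H$. Along a subsequence, $\nabla h_H(v)$ converges to a normal $v^\circ$ at $v$. By symmetry, $\nabla h_H(\pm N)\to\pm N$. From now on we use the normals $g^jv^\circ$ and $\pm N$.

By Stokes' theorem,
$$\int_{\sigma\cap S^2}\xi\,dS_H(\xi)=\frac12\oint y\times dy,$$
where $y=\nabla h_H(\xi)$ and $\xi$ runs around the boundary of $\sigma\cap S^2$. Suppose that $\sigma=\operatorname{pos}(x_1,x_2,x_3)$ and $\sigma'$ share the wall $\operatorname{pos}(x_1,x_2)$. Then
$$p_\sigma-p_{\sigma'}=\frac{J}{\sin\alpha}\,x_1\times x_2,\qquad J=\langle p_\sigma-p_{\sigma'},x_3\rangle.$$
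In the limit, this wall therefore contributes $J\,M(x_1,x_2)/(2\mu(x_1,x_2)\sin\alpha)$ to the integral.

There are three orbits of $2\ell$ walls each. By (4), $J=2\omega\mu(1+c)(t\pm h')$ for $\operatorname{pos}(v,\pm N)$, and $J=2\omega\nu$ for $\operatorname{pos}(v_0,v_1)$. With $M_\pm=M(v,\pm N)$ and $M_0=M(v_0,v_1)$, inequality (5) becomes
$$|K||K^\circ|\ge\frac{4\ell^2}9\Big[(1+c)\big((t+h')M_++(t-h')M_-\big)+M_0\Big].$$

Let $k=\langle v^\circ,N\rangle\in[-1,1]$. By (3) and (4),
$$M_\pm=2\mp(h+k)+s_\pm,\qquad M_0=2(1+c)(t+hk+s_0),$$
with $s_+,s_-,s_0\ge0$. Thus
$$|K||K^\circ|\ge\tfrac89\ell^2(1+c)\,(3t-t^2+\Phi), \tag{6}$$
where
$$\Phi=t^2-hh'+(h-h')k+\tfrac12(t+h')s_++\tfrac12(t-h')s_-+s_0 .$$
For $\Phi=0$, the right side of (6) is the constant in Theorem 1(b). It remains to prove that $\Phi\ge0$.

### 3.3. A convexity constraint

Let $L$ be the section of $K$ by the vertical half-plane through $v$. Its two parts $L_\pm=K\cap\operatorname{pos}(v,\pm N)$ each have normalized area $\mu$.

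**Lemma 5.** *We have $h'\le t$. If $h'=t$, then $QL_+=K\cap\operatorname{pos}(Qv,-N)$.*

*Proof.* Let $f_x(s)$ be the length of $\{r\ge0:sx+rv\in K\}$, and let $I(x)=2\int_0^\infty f_x$. Then $I(v_{\pm1})=\nu$. We show that $I(Qv)\ge\nu$, by Busemann's argument [B].

Write $f_\pm=f_{v_{\pm1}}$. For $0<u<\nu/2$, define $a_\pm(u)$ by $\int_0^{a_\pm}f_\pm=u$. Put $\beta=a_-/(a_++a_-)$ and $a=2\beta a_+$. Then $\beta a_+v_1+(1-\beta)a_-v_{-1}=aQv$. Convexity and the Cauchy–Schwarz inequality give
$$f_{Qv}(a)\,a'\ge2\big(\beta f_++(1-\beta)f_-\big)\Big(\frac{\beta^2}{f_+}+\frac{(1-\beta)^2}{f_-}\Big)\ge2\big(\beta^{3/2}+(1-\beta)^{3/2}\big)^2\ge1,$$
where $f_\pm$ is evaluated at $a_\pm$. Integrating in $u$ gives $I(Qv)\geq\nu$.

The ray through $Qv$ cuts $L_-$ into two parts. One contains $QL_+$, which has area $c\mu$. The other has area $(1+c)h\,I(Qv)$. Hence $\mu\ge c\mu+(1+c)h\nu$, and both claims follow. ∎

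Write $x_+=\max(x,0)$ for real expressions, and put $\delta=(1+c)(h-t)_+$. By (3) there is $q\in K^\circ$ with $\langle q,v\rangle=\langle q,-N\rangle=1/\mu$. By (4),
$$\mu\langle q,Qv\rangle=1+(1+c)(h-t). \tag{7}$$
It follows that
$$y_0:=(1+\delta,1)/\mu\in D(v,N). \tag{8}$$
Indeed, for $h\le t$ this is (3), and for $h>t$ the point $y_0$ is the image of $Qq$.

### 3.4. Proof that $\Phi\ge0$

**Case 1: $\nu>\mu$.** Put $r=\nu/\mu>1$, so that $h\le h'=rh\le t$.

For the wall $\operatorname{pos}(v_0,v_1)$ we have $A+B=2(1+c)(t+hk)$. Let $d_\pm=1-\mu\langle q,v_{\pm1}\rangle$. By (7), $d_++d_-=2(1+c)(t-h)\geq0$. Testing (3) with $q$ and with $gq$ gives
$$M_0\ge r(A+B-Bd_+),\qquad M_0\ge r(A+B-Ad_-).$$
Average these with weights $A$ and $B$, and use $4AB\le(A+B)^2$. The result, which is trivial if $A+B=0$, is
$$M_0\ge(A+B)\,r/r_0,\qquad r_0=\frac{1+t}{1+h}\ge1.$$
Therefore
$$\Phi\ge t^2-h^2-(r-1)h(h+k)+(t+hk)(r/r_0-1)_+ .$$
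For $1\le r\le r_0$, the right side is at least $t^2-h^2-(t-h)h=t(t-h)$. For $r>r_0$ it is affine in $r$. Its slope is smallest at $k=1$, where it equals $t(1-h^2)/(1+t)>0$. If $h=t$, then $r>r_0=1$. So $\Phi>0$ throughout Case 1.

In the remaining cases $\nu\le\mu$, so $h'\le h$. Dropping the terms with $s_-$ and $s_0$ gives
$$\Phi\ge(t+h')\big(t-h+\tfrac12s_+\big)+(h-h')(k+t). \tag{9}$$

**Case 2: $\nu\le\mu$ and $k\ge-t$.** If $h\le t$, then (9) gives $\Phi\ge0$, strictly when $h<t$.

If $h>t$, then (3) and (8) give $s_+\ge(1-k)\delta=2(1-k)(h-t)/(1+t)$. Hence
$$\Phi\ge(k+t)\Big[(h-h')-\frac{t+h'}{1+t}(h-t)\Big]\ge0,$$
because $h'\le t<1$.

**Case 3: $\nu\le\mu$ and $\kappa:=-k>t$.** Let $u=(a,z)$ be a point of $L$ farthest from the axis. Write $u=av+bN$, so that $z=ah+b$. From $\langle v^\circ,u\rangle\le1$ we get $0\le a-1\le\kappa b$. In particular $0\le b\le z\le1$.

The point $\frac12(u+gu)=\frac a2(v_0+v_1)$ lies in $K$, so $\nu\ge a$ by (3). Put $Y=\mu/a-1$. Then
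$$h-h'\le h'Y\le\tfrac12(t+h')Y. \tag{10}$$
By (9), it suffices to prove
$$s_+\ge2(h-t)_++(\kappa-t)Y. \tag{11}$$
Again, this gives $\Phi>0$ when $h<t$.

*Step 1: an inscribed polygon.* Let $a+\eta$ be the area of $L\cap\operatorname{pos}(u,N)$. Then $\eta\ge0$ and $a+\eta+b\le\mu$.

By (2), applied to the arc from $u$ to $N$, the point $y_1=(1-b,a)/(a+\eta)$ lies in $D(v,N)$. So does $(1/a,0)$, by the choice of $u$. Consider the polygonal path
$$(1,-\kappa),\quad(1/a,0),\quad y_0,\quad y_1,\quad(h,1)$$
in $D(v,N)$. Its second coordinate is nondecreasing. The boundary arc with the same endpoints lies to its right, so $M_+\geq\mu\,[\text{path}]$. The same holds if $y_1$ is omitted.

Adding the determinants and taking the better of the two bounds, we get
$$s_+\ge\kappa Y+\delta-\frac{a-1}a+\frac{\Gamma_+}{a+\eta},\qquad\Gamma=(\mu-1)(1-z)-(1+\delta-h)\eta .$$
Set
$$\theta=\mu-a-b-a\delta,\qquad\xi=a-1-tb.$$
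Since $2(h-t)_+=(1+t)\delta$, inequality (11) follows from
$$\Gamma_+\ge(1+\eta/a)(\xi-t\theta). \tag{12}$$

*Step 2: a bound for $\eta$.* If $h\le t$, then $\eta\le\theta$.

If $h>t$, note that $L_-$ contains $Q(L\cap\operatorname{pos}(u,N))$ and the triangle with vertices $0,Qu,v$. These do not overlap, so $\mu\ge c(a+\eta)+cah+z$. This inequality is exactly $c\eta\le\theta$. Also $1+\delta-h=c(1+h)$ in this case.

In both cases, with $\bar h=\max(h,t)$,
$$(1+\delta-h)\eta\le(1+\bar h)\theta. \tag{13}$$

*Step 3: proof of (12).* We may assume that $\xi>t\theta\geq0$. Then $b>0$, and $m=(a-1)/b$ satisfies $t<m\le\kappa\le1$ and $\xi=(m-t)b$.

Since $Qu\in K$ and $(1+hm)a=1+mz$,
$$1\ge\langle v^\circ,Qu\rangle=(1+h\kappa)ca+\kappa z\ge c(1+mz)+mz .$$
Hence $mz\le t$. This has two consequences:
$$t(1+m)(1-z)-(m-t)(z+t)=(1+t)(t-mz)\ge0,$$
$$\xi\le(m-t)z\le t(1-z).$$
As $a\delta\ge\bar h-t$, together they give
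$$t\big((1+m)b+a\delta\big)(1-z)\ge\xi(z+\bar h).$$
Now $\mu-1=(1+m)b+a\delta+\theta$. So (13) yields
$$\Gamma\ge\big((1+m)b+a\delta\big)(1-z)-\theta(z+\bar h)\ge\frac{z+\bar h}t(\xi-t\theta)\ge\Big(1+\frac zt\Big)(\xi-t\theta).$$

Since $a\geq1$, it remains to check that $t\eta\le z$. If $h\le t$, then $t\eta\le t\theta<\xi\le b\le z$. If $h>t$, then $t\eta\le t\theta/c<\xi/c\le(1+t)b\le b+ah=z$. This proves (12), and with it the inequality in Theorem 1(b).

### 3.5. Equality

The convex hull of the orbit of $(1,1)$ has volume $\frac23\ell(1+2c)\sin\alpha$. The vertices of its polar are $\pm N$ and the orbit of $(1+t,-t)$, and the polar has volume $\frac23\ell(1+t)^2\sin\alpha$. So antiprisms and their polars attain the bound.

Conversely, suppose that equality holds. Then $\Phi=0$, so we are in Case 2 or 3, with $h\ge t$. Equality also holds in (5). The support of $S_{K^\circ}$ contains the directions of all extreme points of $K$ [S, Theorem 4.5.3]. Hence $\psi=1$ at every extreme point of $K$.

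*(i) $\mu=1$.* Then $\nu=1$ and $h=h'=t$. The midpoint $Qv$ of $[v_{-1},v_1]$ lies in the open segment $(-N,v)\subset\partial K$. So the planar quadrilateral with vertices $-N,v_{-1},v,v_1$ has a relative interior point on $\partial K$, and therefore lies in $\partial K$. Its images under the powers of $g$ cover $\partial K$. Thus $K$ is the polar of an antiprism.

*(ii) $\mu>1$ and $h'<t$.* In Case 3 we would have $Y>0$, since $\mu\ge a+b$ and $b=0$ forces $a=1$. The second inequality in (10) would then be strict, giving $\Phi>0$. So $k\ge-t$.

Also $s_-=0$. By the equality case of (3), $L_-$ is the whole quadrilateral cut out by the supporting lines at $v$ and $-N$. This gives $\mu=(2+h+k)/(1-hk)$. The corresponding quadrilateral containing $L_+$ has area $(2-h-k)/(1-hk)$, so $h+k\le0$.

Hence $h=t=-k$, and $L$ is a trapezoid with outer corners $u=(1/(1-t),1)$ and $Qu$. The triangle with vertices $u,gu,g^{-1}u$ contains the boundary point $v$ in its relative interior, so it lies in $\partial K$. Therefore $K$ is the antiprism spanned by the orbit of $u$.

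*(iii) $\mu>1$ and $h'=t$.* Let $\gamma$ be the arc of $\partial K$ from $v$ to $N$. By Lemma 5, $Q\gamma\subset\partial K$. Hence the parallel segments $[gx,g^{-1}x]$, for $x\in\gamma$, form a cylindrical surface $Z\subset\partial K$.

This surface lies in the union of the two cones $\sigma,\sigma'$ adjacent to $\operatorname{pos}(v,-N)$. Moreover $p_\sigma=p_{\sigma'}$, because $h'=t$. An extreme point $x\in\sigma\cup\sigma'$ of $K$ satisfies $\langle p_\sigma,x\rangle=\langle p_{\sigma'},x\rangle=1$. Since these vectors are averages of normals, $x$ lies on the tangent plane at almost every point of $Z$.

As $\gamma$ is not a segment, it must consist of two segments with a common endpoint $u$, and $x\in[gu,g^{-1}u]$. So $x=g^{\pm1}u$. The extreme points of $K$ therefore form a single orbit. ∎

## 4. Funk balls: proof of Theorem 4

Put
$$w(s)=\frac1{1-\tau s},\qquad m=\int_{-1}^1w=\frac1\tau\log\frac{1+\tau}{1-\tau}.$$
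For $x\in K$, the projective map $p\mapsto w(\langle p,x\rangle)p$ sends $K^\circ$ onto $(K-\tau x)^\circ$. Its Jacobian is $w(\langle p,x\rangle)^{n+1}$. So we must prove
$$\mathcal F(K):=\int_K\int_{K^\circ}w(\langle p,x\rangle)^{n+1}dp\,dx\ \ge\ \frac{(2m)^n}{n!}.$$
The same map sends simplices to simplices. Hence, for a basis $B\subset K^\circ$,
$$\int_{\operatorname{conv}(0,B)}w(\langle p,x\rangle)^{n+1}dp=\frac{|\det B|}{n!}\prod_{a\in B}w(\langle a,x\rangle). \tag{14}$$

### 4.1. The lens

Define $s(\theta)$ for $0\le\theta\le\pi$ by
$$\int_{s(\theta)}^1w=\frac{m\theta}\pi,$$
and extend it by $s(\theta+\pi)=-s(\theta)$. This function is Lipschitz. So there is an odd holomorphic function $F$ on the unit disc, continuous up to the boundary, with $F(e^{i\theta})=s(\theta)+i\eta(\theta)$, where $\eta$ is the conjugate function of $s$. Define $\lambda$ on $[-1,1]$ by $\lambda(s(\theta))=\eta(\theta)$ for $0\le\theta\le\pi$. Then $\lambda(-1)=-\lambda(1)$.

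On $(0,\pi)$ we have $s'=-\frac m\pi(1-\tau s)$. As distributions on the circle,
$$s''-\frac{m\tau}\pi s'=-\frac{2m}\pi(\delta_0-\delta_\pi).$$
Conjugation commutes with differentiation, and the conjugate of $\delta_0-\delta_\pi$ is $1/(\pi\sin\theta)$ on $(0,\pi)$. Therefore
$$\lambda''(s(\theta))=\frac{\eta''-\frac{m\tau}\pi\eta'}{(s')^2}=-\frac{2\,w(s(\theta))^2}{m\sin\theta}.$$

Thus $\lambda$ is real analytic and strictly concave on $(-1,1)$. The function $\lambda_0(s)=\lambda(s)-\lambda(1)s$ is positive there and vanishes at $\pm1$. Integrating twice near the endpoints gives
$$\lambda_0(\pm(1-\varepsilon))\sim c_\pm\,\varepsilon\log(1/\varepsilon)\quad(\varepsilon\downarrow0),\qquad c_\pm=\tfrac2\pi w(\pm1)>0. \tag{15}$$
The curve $F(e^{i\theta})$ runs once around the boundary of the convex domain
$$\mathcal D=\{s+iy:\ |s|<1,\ -\lambda(-s)<y<\lambda(s)\}.$$
By the argument principle, $F$ maps the disc conformally onto $\mathcal D$.

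### 4.2. The inequality

By continuity, we may assume that $K^\circ=\operatorname{conv}\mathcal A$, where $\mathcal A=\{\pm b_1,\dots,\pm b_N\}$ is *generic*: no affine hyperplane missing $0$ contains $n+1$ points of $\mathcal A$. Extend the scalar product bilinearly to $\mathbb C^n$, and put
$$\Omega=\{z\in\mathbb C^n:\langle b_j,z\rangle\in\mathcal D\text{ for all }j\},\qquad g_j(z)=F^{-1}(\langle b_j,z\rangle).$$

Let $I$ range over the index sets for which $(b_j)_{j\in I}$ is a basis. Let $z_I(\zeta)$ be the solution of $\langle b_j,z\rangle=F(\zeta_j)$, $j\in I$. Let $P_I$ be the probability that $z_I(\zeta)\in\overline\Omega$ when the $\zeta_j$ are independent and uniform on the unit circle.

**Lemma 6.** $\sum_IP_I\ge1$.

*Proof.* For a positive integer $k$, let $f=(g_1^k,\dots,g_N^k)$. The sets $\{|f|<r\}$, $r<1$, are relatively compact in $\Omega$. The only zero of $f$ is $0$, and $\log|f|=k\log|z|+O(1)$ near it. By the monotonicity and comparison theorems for generalized Lelong numbers [D, Chapter III, §§5 and 7], the quantity
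$$r^{-2n}\int_{|f|<r}\Big(\frac i{2\pi}\partial\bar\partial|f|^2\Big)^n$$
is nondecreasing in $r$ and tends to $k^n$ as $r\to0$. The Cauchy–Binet formula then gives
$$k^n\le\frac{n!}{\pi^n}\sum_I\int_{|f|<1}\big|\det(\partial f_j)_{j\in I}\big|^2 .$$

In the term $I$, use the coordinates $g_j=r_j^{1/(2k)}e^{i\theta_j}$, $j\in I$. The measure being integrated becomes $(k/2)^n\,dr\,d\theta$, and the domain lies in $\{\sum r_j<1\}$. Hence
$$1\le\sum_I\Pr\Big[z_I\big((r_j^{1/(2k)}e^{i\theta_j})_{j\in I}\big)\in\Omega\Big],$$
where $r$ is uniform on $\{r_j>0,\ \sum r_j<1\}$ and the $\theta_j$ are independent and uniform. Let $k\to\infty$. Since $F$ is continuous on the closed disc and $\overline\Omega$ is closed, the reverse Fatou lemma finishes the proof. ∎

A point $x+iy$ lies in $\overline\Omega$ exactly when $x\in K$ and $y$ belongs to the polytope
$$L_x=\{y:\langle a,y\rangle\le\lambda(\langle a,x\rangle)\text{ for all }a\in\mathcal A\}.$$
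Call a basis $B\subset\mathcal A$ *tight at $x$* if some $y\in L_x$ gives equality for all $a\in B$.

In computing $P_I$, replace $(b_j,\zeta_j)$ by $(-b_j,-\zeta_j)$ whenever $\zeta_j$ is in the lower half-circle. On the upper half-circle, $|d\theta|/(2\pi)=w(s)|ds|/(2m)$. So Lemma 6 becomes
$$(2m)^n\le\int_K\ \sum_{B\text{ tight at }x}|\det B|\prod_{a\in B}w(\langle a,x\rangle)\,dx. \tag{16}$$

Suppose that two different tight bases determine the same vertex of $L_x$. Then for some basis $B$ and some $a=\sum_{b\in B}\gamma_bb\in\mathcal A\setminus B$,
$$\lambda(\langle a,x\rangle)=\sum_{b\in B}\gamma_b\,\lambda(\langle b,x\rangle).$$
This equation is real analytic on $\operatorname{int}K$. It fails at $x=0$, because $\lambda(0)>0$ and, by genericity, $\sum\gamma_b\ne1$. So it holds only on a null set.

For almost every $x$, the cones $\operatorname{pos}B$ over tight bases are thus the normal cones of $L_x$ at distinct vertices. In particular, they have disjoint interiors. Let $\Sigma_x\subset K^\circ$ be the union of the simplices $\operatorname{conv}(0,B)$ over tight $B$. By (14) and (16),
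$$\frac{(2m)^n}{n!}\le\int_K\int_{\Sigma_x}w(\langle p,x\rangle)^{n+1}dp\,dx\le\mathcal F(K). \tag{17}$$
This proves the inequality.

### 4.3. Equality

Clearly $\mathcal F(K)=\mathcal F(K^\circ)$. Also, $n!\,\mathcal F$ is multiplicative under Cartesian products [FVW, Lemma 3.3]. So Hanner polytopes attain equality.

Conversely, let $K$ be any body attaining equality, and let $\|\cdot\|$ be the norm with unit ball $K^\circ$. For $x\in K$, define the *cost* of a representation
$$p=\sum\beta_ja_j,\qquad\beta_j\ge0,\quad a_j\in K^\circ,$$
to be $\sum\beta_j\lambda_0(\langle a_j,x\rangle)$.

**Claim.** *For every $x\in K$ and $p\in\mathbb R^n$, some representation of minimal cost has at most $n$ terms and satisfies $\sum\beta_j\le\|p\|$.*

To prove this, we may take $\|p\|=1$. Approximate $K$ by generic polytopes $K_l$. By (17), the set of pairs $(x',p')\in K_l\times K_l^\circ$ with $p'\notin\Sigma_{x'}$ has measure tending to zero. So $(x,p)$ is a limit of pairs $(x_l,p_l)$ with $p_l\in\Sigma_{x_l}$.

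Let $y_l$ be the corresponding vertex of $L_{x_l}$. By concavity of $\lambda$, the inequality $\langle a,y_l\rangle\le\lambda(\langle a,x_l\rangle)$ holds for all $a\in K_l^\circ$. In particular, the $y_l$ are bounded.

Pass to a convergent subsequence and put $y=\lim y_l-\lambda(1)x$. We obtain $p=\sum_{j\le n}\beta_ja_j$ with $\sum\beta_j\le1$. Moreover $\langle a,y\rangle\le\lambda_0(\langle a,x\rangle)$ on $K^\circ$, with equality at each $a_j$. This representation has cost $\langle p,y\rangle$, which is a lower bound for the cost of every representation. The claim follows.

We apply the claim to $\tilde K=(K^\circ\times[-1,1])^\circ$, which also attains equality. Fix nonzero $p_1,p_2\in\mathbb R^n$ and $x\in\operatorname{int}K$. Use the point $(\varepsilon x,1-\varepsilon)\in\tilde K$ and the vector
$$\tilde p=(p_1,\|p_1\|)-(p_2,\|p_2\|),$$
whose norm is $\|p_1-p_2\|$. By (15), the displayed representation of $\tilde p$ has cost
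$$\big[c_+(\|p_1\|-\langle p_1,x\rangle)+c_-(\|p_2\|-\langle p_2,x\rangle)+o(1)\big]\,\varepsilon\log(1/\varepsilon).$$

Take the minimal representations $\tilde p=\sum\beta_j(q_j,\sigma_j)$ supplied by the claim. Let $\varepsilon\to0$ along a sequence on which they converge. Their cost tends to zero, so $\sigma_j\to\pm1$ whenever $\lim\beta_j>0$. Since $\lambda_0$ is monotone near each endpoint, such a term costs at least
$$\beta_j\big[c_\pm(1\mp\langle q_j,x\rangle)+o(1)\big]\varepsilon\log(1/\varepsilon).$$

Group the limiting terms by the sign of $\sigma_j$. This gives $\tilde p=(u_1,r_1)-(u_2,r_2)$, with $\|u_j\|\le r_j$ and $r_1+r_2\le\|p_1-p_2\|$. Comparing costs,
$$c_+(r_1-\langle u_1,x\rangle)+c_-(r_2-\langle u_2,x\rangle)\le c_+(\|p_1\|-\langle p_1,x\rangle)+c_-(\|p_2\|-\langle p_2,x\rangle).$$
The vector $(q,r)=(p_j-u_j,\|p_j\|-r_j)$ is the same for $j=1,2$. The last inequality says that $\langle q,x\rangle\le r$.

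The triangle inequality forces $r_1+r_2=\|p_1-p_2\|$. Hence
$$r=\tfrac12(\|p_1\|+\|p_2\|-\|p_1-p_2\|),\qquad r_j=\|p_j\|-r,$$
and these numbers do not depend on $x$. So for every $x\in\operatorname{int}K$, the intersection of closed balls $B(p_1,r_1)\cap B(p_2,r_2)$ contains a point $q$ with $\langle q,x\rangle\le r$. By the separation theorem, this intersection meets $B(0,r)$.

After translation, we have shown that any three points $p_0,p_1,p_2$ have a *median*: a point $q$ whose distances $d_j=\|q-p_j\|$ satisfy $d_i+d_j=\|p_i-p_j\|$ for $i\ne j$.

Now let three closed balls $B(p_j,R_j)$ meet pairwise. Then $R_i+R_j\ge d_i+d_j$ for $i\neq j$, so $R_j<d_j$ for at most one $j$. If there is such a $j$, move $q$ towards $p_j$ by the distance $d_j-R_j$. The resulting point lies in all three balls.

By the theorem of Hansen and Lima [HL], a finite-dimensional real normed space in which any three pairwise intersecting closed balls have a common point is obtained from lines by $\ell_1$- and $\ell_\infty$-sums. So $K^\circ$, and hence $K$, is a linear image of a Hanner polytope. ∎
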